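\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{Claim*}{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\Nb}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\up}{{\uparrow}}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\halt}{\mathsf{halt}}

\title{On fragments of the theory of the computably enumerable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\E$ denote the lattice of computably enumerable sets. We determine the number of quantifier blocks at which the first-order theory of $\E$ becomes undecidable. In the language of lattices, the $\Sigma_3$-theory of $\E$ is decidable and the $\Sigma_4$-theory is undecidable. In the language with inclusion alone, the $\Sigma_4$-theory is decidable and the $\Sigma_5$-theory is undecidable. Furthermore, the lattice $\E^*$ of computably enumerable sets modulo finite sets has an undecidable $\Sigma_4$-theory.
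\end{abstract}

\maketitle

\section{Introduction}

The study of the computably enumerable (c.e.)\ sets under inclusion goes back to Post~\cite{Post}. These sets form a distributive lattice $\E$, in which classical notions such as computable, simple, and maximal have short first-order definitions. It is natural to ask how complicated statements about $\E$ can be before no algorithm decides them. A sentence is $\Sigma_k$ if it has a prenex form with $k$ alternating blocks of quantifiers, the first existential. The \emph{$\Sigma_k$-theory} of a structure is the set of $\Sigma_k$ sentences true in it. The count depends on whether one uses the \emph{language of lattices} $\{\cup,\cap,\emptyset,\Nb\}$ or the \emph{language of inclusion} $\{\subseteq\}$. We use the former unless stated otherwise.

Lachlan~\cite{Lachlan} gave a decision procedure for sentences with two blocks in 1968, working in the quotient $\E^*$ of $\E$ by the finite sets. Lerman and Soare~\cite{LermanSoare} extended his procedure to a larger class of sentences. In the other direction, Herrmann~\cite{Herrmann} and Harrington showed that the full theory is undecidable, and Harrington and Nies~\cite{HarringtonNies} showed that it interprets true arithmetic. Harrington's proof gives undecidability at eight blocks (see~\cite{LemppNies}), and Nies~\cite{Nies} reached six blocks for $\E^*$. Lempp and Nies~\cite{LemppNies} call it ``a persistent open problem'' to determine the least $k$ for which the $\Sigma_k$-theory of $\E$ is undecidable.

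We solve this problem for both languages.
\begin{itemize}
\item The $\Sigma_3$-theory of $\E$ is decidable. This remains true with predicates that count the elements of Boolean combinations of sets (Theorem~\ref{thm-Dec}).

\medskip

\item The $\Sigma_4$-theories of $\E$ and of $\E^*$ are undecidable (Theorem~\ref{thm-Undec}).

\medskip

\item The least $k$ for which the $\Sigma_k$-theory of $\E$ is undecidable is $4$ in the language of lattices and $5$ in the language of inclusion (Theorem~\ref{thm-Main}).
\end{itemize}
Our decision procedure uses the finite sets in an essential way. It does not decide the $\Sigma_3$-theory of $\E^*$, so for the quotient we leave open whether the least undecidable level is $3$ or $4$.

Both proofs replace numbers by ultrafilters on countable algebras of sets. These can be thought of as the types of non-standard elements in effective ultrapowers of arithmetic, as in Hirschfeld~\cite{Hirschfeld}. The arguments build on earlier work in the following ways.
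\begin{itemize}
\item The ordered space of \emph{points} in Section~\ref{sec-Points} is the Priestley dual of $\E^*$, studied by Shavrukov~\cite{Shavrukov}. Lemma~\ref{lem-Ideal} is a form of the $\Sigma^0_3$ case of the ideal definability lemma of~\cite{HarringtonNies}, and Lemma~\ref{lem-Split} adapts the splitting theorem of Owings~\cite{Owings}. We prove the versions that we need.

\medskip

\item Lachlan's procedure rests on special embeddings of finite lattices, built from maximal sets, small major subsets, and splittings. We use embeddings of the same kind. The new fact is that they suffice to witness every true $\Sigma_3$ sentence.

\medskip

\item The earlier undecidability proofs code structures into $\E$ with parameters. We instead simulate a machine, and we save quantifiers with the device from Harrington's definition of the creative sets (see~\cite[Section~XV.1]{Soare}). The closest result in spirit is Kummer's theorem~\cite{Kummer} that the set of \emph{uniformly} valid $\Pi_2$ sentences of $\E$ is undecidable. We do not use that theorem.
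\end{itemize}

Section~\ref{sec-Points} collects the tools concerning splits and points. Section~\ref{sec-Dec} gives the decision procedure. In Section~\ref{sec-Undec} we express the non-halting of a machine by a $\Sigma_4$ sentence. Section~\ref{sec-Incl} transfers both results to the language of inclusion.

\section{Splits and points of computably enumerable sets}\label{sec-Points}

Our computability-theoretic terminology is that of~\cite{Soare}. We write $\Sigma^0_k$ and $\Pi^0_k$ for the arithmetical hierarchy, and $A \subseteq^* B$ when $A \sm B$ is finite. Let $(W_e)_{e \in \Nb}$ be the usual list of c.e.\ sets, and let $W_e[s] \subseteq \{0,\dots,s-1\}$ be the part of $W_e$ enumerated by stage $s$. The relation $x \in W_e[s]$ is primitive recursive. The notation $A[s]$ refers to a fixed index for $A$.

A \emph{split} of a c.e.\ set $A$ is a c.e.\ set $Y \subseteq A$ such that $A \sm Y$ is c.e. The splits of $A$ form a Boolean algebra that contains $A \cap R$ for every computable $R$, and a split of a split of $A$ is a split of $A$. We often use the \emph{reduction property}: any two c.e.\ sets have disjoint c.e.\ subsets with the same union.

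A \emph{$\Sigma^0_3$ family} is a family $\{W_e : e \in J\}$ where $J$ is $\Sigma^0_3$. For any such family there is a uniformly c.e.\ sequence that includes every member of the family and whose other terms are finite. To see this, take a computable $g$ such that $e \in J$ if and only if some $W_{g(e,j)}$ is infinite, and let term $\la e,j \ra$ be $\bigcup\{W_e[s] : s \leq |W_{g(e,j)}|\}$.

\subsection*{Ideals of splits}

\begin{Lemma}\label{lem-Ideal}
Let $A$ be c.e., and let $\Y$ be a $\Sigma^0_3$ family of subsets of $A$. There is a c.e.\ set $V \subseteq A$ with the following properties.
\begin{enumerate}[(1)]
\item If $Y \in \Y$, or if $Y$ is a computable subset of $A$, then $Y \subseteq^* V$.
\item If $Y$ is a split of $A$ and $Y \subseteq^* V$, then $Y$ is covered by finitely many members of $\Y$ and a computable subset of $A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Add the computable subsets of $A$ to $\Y$. The family remains $\Sigma^0_3$, so it has a uniformly c.e.\ listing $(Y_n)_{n \in \Nb}$. Let $s_x$ be the stage at which $x$ enters $A$. Let $\ell_e(s)$ be the greatest $\ell \leq s$ such that every element of $A[\ell]$ is in $W_e[s]$ or was put into $V$ before stage $s$. At stage $s$, put $x \in A[s]$ into $V$ if there is an $n \leq s$ such that
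\[
x \in Y_n[s] \quad\text{and}\quad (\forall e \leq n)\bigl(x < \ell_e(s_x) \rightarrow x \in W_e[s]\bigr).
\]
Each $\ell_e$ is non-decreasing, and it is unbounded if and only if $A \subseteq V \cup W_e$.

For (1), suppose that $x \in Y_n \sm V$ exceeds all values of the bounded functions among $\ell_0,\dots,\ell_n$. If $e \leq n$ and $x < \ell_e(s_x)$, then $\ell_e$ is unbounded, so $x \in W_e$. Hence $x$ is eventually put into $V$, a contradiction.

For (2), let $W_e = (A \sm Y) \cup (Y \sm V)$. Then $\ell_e$ is unbounded, so $R = \{x \in A : \ell_e(s_x) \leq x\}$ is computable. An element of $(Y \cap V) \sm R$ is not in $W_e$, so it was put into $V$ on account of some $n < e$. Thus $Y \subseteq^* R \cup \bigcup_{n<e} Y_n$.
\end{proof}

\subsection*{Points}

A \emph{point} is a non-principal ultrafilter of the Boolean algebra generated by the c.e.\ sets. We say that the point $p$ \emph{lies in} $Y$ if $Y \in p$. Write $p \leq q$ if $q$ lies in every c.e.\ set in which $p$ lies. This partially orders the set $\X$ of points. By \emph{compactness} we mean the following fact: if all finite intersections from a family of Boolean combinations of c.e.\ sets are infinite, then some point lies in every member of the family. An \emph{entry point} of a c.e.\ set $A$ is a point that is minimal among the points lying in $A$.

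\begin{Lemma}\label{lem-Points}
Let $A$ be c.e.
\begin{enumerate}[(1)]
\item The points below a given point $q$ form a chain. If $q$ lies in $A$, then this chain contains an entry point of $A$.
\item If an entry point of $A$ lies in a c.e.\ set $W$, then it lies in a split of $A$ contained in $W$.
\item If $p \leq z$ and $p$ does not lie in $A$, then $z$ lies in no computable subset of $A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), suppose that $p,p' \leq q$ are incomparable. There are c.e.\ sets $W,W'$ such that $p$ lies in $W \sm W'$ and $p'$ lies in $W' \sm W$. By reduction we may take them disjoint, yet $q$ lies in both. So the points below $q$ form a chain. Now consider $A$ together with the complements of those c.e.\ sets that are missed by some point $z \leq q$ lying in $A$. Any finitely many of these sets contain a common point of the chain. Compactness gives a point lying in all of them, which is an entry point of $A$ below $q$.

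For (2), let $z$ be the entry point. No point below $z$ lies in $A \sm W$. By compactness, there is a c.e.\ set $W'$ in which $z$ does not lie such that $A \subseteq W \cup W'$. Apply reduction to $A \cap W$ and $A \cap W'$.

For (3), if $R \subseteq A$ is computable, then $p$ lies in the c.e.\ set $\Nb \sm R$, and hence so does $z$.
\end{proof}

\begin{Corollary}\label{cor-Entry}
Let $A$, $\Y$, and $V$ be as in Lemma~\ref{lem-Ideal}. Every minimal point of $\X$ that lies in $A$ lies in $V$. An entry point of $A$ that is not minimal in $\X$ and lies in no member of $\Y$ does not lie in $V$.
\end{Corollary}

\begin{proof}
A minimal point is an entry point of $\Nb$. If it lies in $A$, then it lies in a computable subset of $A$ by Lemma~\ref{lem-Points}(2). The second statement follows from Lemma~\ref{lem-Points}(2),(3) and Lemma~\ref{lem-Ideal}(2).
\end{proof}

The next lemma lets us duplicate a point, both side by side and one above the other.

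\begin{Lemma}\label{lem-Split}
Let $A$ be c.e., let $\Y$ be a $\Sigma^0_3$ family, and let $K$ be the set of points lying in no member of $\Y$. There are a partition of $A$ into uniformly c.e.\ sets $A_0,A_1,\dots$ and a c.e.\ set $V \subseteq A$ such that the following hold whenever $p < z$, $z \in K$, $z$ lies in $A$, and $p$ does not lie in $A$.
\begin{enumerate}[(1)]
\item For every $j$, some point of $K$ above $p$ lies in $A_j$.
\item There are $z_0,z_1 \in K$ with $p < z_0 < z_1$ such that $z_0$ lies in $A \sm V$ and $z_1$ lies in $V$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $I$ be the ideal of $\E$ generated by $\Y$, the finite sets, and the computable subsets of $A$. Choose a uniformly c.e.\ sequence $Y_0 \subseteq Y_1 \subseteq \cdots$ that is cofinal in $I$. Let $s_x$ be the stage at which $x$ enters $A$, with $s_x = \infty$ if $x \notin A$. Let $Z_e = \{x \in A : x \in W_e[s_x]\}$.

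For $r = \la e,j,n \ra$, let $\ell_r(s)$ be the greatest $\ell \leq s$ such that all elements of $Z_e$ placed in $A_j$ before stage $\ell$ are in $Y_n[s]$. When $x$ enters $A$ at stage $s$, find the least $r = \la e,j,n \ra \leq s$ with $x \in Z_e$ and $x < \ell_r(s)$, and let $r$ place $x$ in $A_j$. If there is no such $r$, place $x$ in $A_0$.

The set of numbers placed by $r$ is in $I$, because it is finite if $\ell_r$ is bounded and is contained in $Y_n$ otherwise. Suppose that $Z_e \cap A_j \in I$. Then $\ell_r$ is unbounded for some $r = \la e,j,n \ra$. Outside the computable set $\{x \in A : s_x < r \text{ or } \ell_r(s_x) \leq x\}$, every element of $Z_e$ is placed by some $r' \leq r$. Hence $Z_e \in I$.

Let $p$ and $z$ be as in the statement. By Lemma~\ref{lem-Points}(3), $z$ lies in no member of $I$. Suppose that $p$ lies in $W_e$. The c.e.\ set $W = \{x : (\exists s \leq s_x)(x \in W_e[s])\}$ satisfies $W_e \subseteq W \cup A$ and $W \cap A = Z_e$. So $p$ lies in $W$ and $z$ lies in $Z_e$. Thus $Z_e \notin I$, and therefore $W_e \cap A_j \notin I$. By compactness, some point above $p$ lies in $A_j$ and in no member of $I$. This proves (1).

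For (2), obtain $V$ by applying Lemma~\ref{lem-Ideal} to $A$ and the family $\{Y \cap A : Y \in \Y\} \cup \{A_j : j \in \Nb\}$. The points given by (1) all lie in $V$. By compactness, there is a $z_1 \in K$ above $p$ that lies in $V$ and in no $A_j$. Let $z_0$ be the entry point of $A$ below $z_1$. Then $p < z_0$, $z_0 \in K$, and $z_0$ lies in no $A_j$. So $z_0$ does not lie in $V$ by Corollary~\ref{cor-Entry}.
\end{proof}

By merging pieces, item (1) also holds for a partition of $A$ into any prescribed positive finite number of c.e.\ sets.

\section{A decision procedure for the \texorpdfstring{$\Sigma_3$}{Sigma-3}-theory}\label{sec-Dec}

In this section we work in the \emph{counting language}. It extends the language of lattices by an atomic formula $|b(\vec{x})| \geq k$ for every Boolean combination $b$ of variables and every $k \in \Nb$. The plan is to describe a tuple of c.e.\ sets by a finite forest, and then to determine which forests must occur among the extensions of the tuple.

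\subsection*{Colorings and forests}

Let $P$ be a finite partial order, and write $\up c = \{c' : c' \geq c\}$. A \emph{$P$-coloring} of a c.e.\ set $A$ is a map $f \colon A \to P$ such that $f^{-1}(\up c)$ is c.e.\ for every $c$. The domain is $\Nb$ unless specified. The sets $f^{-1}(c)$ are the \emph{cells} of $f$, and $\nu_f(c) \in \Nb \cup \{\infty\}$ is the size of $f^{-1}(c)$. Colorings are closed under finite changes and under composition with monotone maps. An $n$-tuple of c.e.\ sets is the same thing as a $\{0,1\}^n$-coloring.

A point $z$ lying in $A$ lies in exactly one cell, whose color we denote by $f(z)$. This map on points is monotone and is unaffected by finite changes to $f$. A \emph{section} of $f$ is a monotone map $\xi \colon P \to \X$ with $f(\xi(c)) = c$ for all $c$.

A \emph{forest} is a partial order in which the predecessors of each element form a chain. Thus roots are minimal and leaves are maximal. A \emph{$P$-forest} is a forest $T$ with a monotone labeling $\lambda_T \colon T \to P$. Two $P$-forests are \emph{equivalent} if there are label-preserving monotone maps between them in both directions. By Lemma~\ref{lem-Points}, $(\X,f)$ is a $P$-forest for every $P$-coloring $f$.

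Every finite $P$-forest is equivalent to one of size at most $\beta(P)$, where $\beta$ is a computable function. Indeed, first map each node to the least node below or equal to it with the same label. The resulting forest has height at most $|P|$. Then, working down from the leaves, identify siblings, and finally roots, that carry isomorphic labeled subtrees.

\begin{Lemma}\label{lem-Forest}
For every $P$-coloring $f$, there are a $P$-forest $T$ with $|T| \leq \beta(P)$ and a $T$-coloring $t$ with a section such that $f$ and $\lambda_T \circ t$ differ only finitely. In particular, $T$ is equivalent to $(\X,f)$.
\end{Lemma}

\begin{proof}
Given $n$, enumerate the sets $f^{-1}(\up c)$ for $c \in P$ and the sets $W_0,\dots,W_n$. Assign to each number the list of those sets that it enters, in order of entry. Let $T_n$ consist of the lists assigned to infinitely many numbers, ordered by extension. The list of $x$ determines $f(x)$ monotonically. So $T_n$ is a $P$-forest, and up to a finite change $f$ factors through a $T_n$-coloring.

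Choose $T$ of size at most $\beta(P)$ that is equivalent to $T_n$ for infinitely many $n$. Up to a finite change, $f = \lambda_T \circ t$ for some $T$-coloring $t$. For each of these $n$, the map $T \to T_n$ lets us choose numbers $x_{n,v} > n$ for $v \in T$ such that $f(x_{n,v}) = \lambda_T(v)$, and such that $x_{n,v} \in W_e$ implies $x_{n,v'} \in W_e$ whenever $v \leq v'$ and $e \leq n$. Fix a non-principal ultrafilter on the set of these $n$, and let $\xi(v)$ lie in $Y$ when $\{n : x_{n,v} \in Y\}$ is in the ultrafilter. Then $\xi \colon T \to \X$ is monotone and preserves labels.

Now take a triple $(T,t,\xi)$ with these properties and with $|T|$ least. The map $t \circ \xi \colon T \to T$ is onto, for otherwise we could replace $T$ by its image and $t$ by $t \circ \xi \circ t$. Hence it is an automorphism, and $\xi \circ (t \circ \xi)^{-1}$ is a section of $t$.
\end{proof}

A color in $\{0,1\}^{n+l}$ is \emph{over} its restriction to the first $n$ coordinates. A $\{0,1\}^{n+l}$-coloring $g$ \emph{refines} a $\{0,1\}^n$-coloring $f$ if $g(x)$ is over $f(x)$ for all $x$.

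\begin{Lemma}\label{lem-Exist}
Given an existential formula $\varphi(x_1,\dots,x_n)$ of the counting language, one can compute a number $k$ and an algorithm that decides whether a $\{0,1\}^n$-coloring $f$ satisfies $\varphi$ from the function $\min(\nu_f,k)$ and any finite forest equivalent to $(\X,f)$.
\end{Lemma}

\begin{proof}
Let $\varphi$ have $l$ quantifiers. For a suitable $k_0 \geq 1$, whether a refinement $g$ of $f$ satisfies the matrix of $\varphi$ depends only on $\min(\nu_g,k_0)$. So fix $\mu \colon \{0,1\}^{n+l} \to \{0,\dots,k_0\}$, and let $G = \mu^{-1}(k_0)$. Let $T$ be a finite forest equivalent to $(\X,f)$. We show that $\mu = \min(\nu_g,k_0)$ for some refinement $g$ of $f$ if and only if the following hold.
\begin{itemize}
\item There is a monotone map $T \to G$ sending each node to a color over its label.
\item For each $c \in \{0,1\}^n$, the sum of $\mu(c')$ for $c'$ over $c$ is at most $\nu_f(c)$, with equality if no member of $G$ is over $c$.
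\end{itemize}
This suffices, with $k = 2^l k_0 + 1$.

If $g$ exists, then it maps $\X$ into $G$, which gives the first condition. The second is clear. Conversely, the first condition is invariant under equivalence, so we may take $T$ and $t$ as in Lemma~\ref{lem-Forest}. Compose $t$ with the map into $G$. After a finite change, this refines $f$ and uses only colors from $G$ on the infinite cells of $f$. By the second condition, recoloring finitely many more numbers gives every cell the size that $\mu$ requires.
\end{proof}

\subsection*{Unfoldings}

\begin{Definition}
An \emph{unfolding} of a finite forest $T$ is a finite forest $S$ with a monotone map $\sigma \colon S \to T$, where $S$ is the disjoint union of forests $S_0$ and $S_1$ satisfying the following conditions.
\begin{itemize}
\item The roots of $S_0$ are mapped bijectively to the roots of $T$, and no other node of $S_0$ is mapped to a root.
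\item Each child of a node $s \in S_0$ is mapped to $\sigma(s)$ or to a child of $\sigma(s)$. If none is mapped to $\sigma(s)$, then the children of $s$ are mapped onto the children of $\sigma(s)$.
\item Each tree of $S_1$ is mapped to a single leaf of $T$.
\end{itemize}
\end{Definition}

We first construct, in the manner of Lachlan~\cite{Lachlan}, a $T$-coloring in which all finite configurations of points come from unfoldings. We then show that every $T$-coloring with a section realizes all unfoldings.

\begin{Lemma}\label{lem-Canon}
Every non-empty finite forest $T$ has a $T$-coloring $t$ with a section and with the following property. For every finite $\Gamma \subseteq \X$, there are an unfolding $(S,\sigma)$ of $T$ with $|S| \leq (|\Gamma|+1)|T|$ and monotone maps $\iota \colon \Gamma \to S$ and $\rho \colon S \to \X$ such that $t \circ \rho = \sigma$ and $\rho \circ \iota$ is the identity.
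\end{Lemma}

\begin{proof}
We define the sets $A_w = t^{-1}(\up w)$ starting from the roots. Partition $\Nb$ into infinite computable sets $A_r$, one for each root $r$. Suppose that $A_w$ is defined and that $w$ is not a leaf.
\begin{itemize}
\item If $w$ is a root, use Friedberg's maximal set theorem~\cite{Friedberg} to choose a c.e.\ $V_w \subseteq A_w$ such that $A_w \sm V_w$ is \emph{cohesive}: it is infinite, and no c.e.\ set divides it into two infinite parts. Exactly one point $p_w$ lies in $A_w \sm V_w$.
\item If $w$ is not a root, obtain $V_w \subseteq A_w$ from Lemma~\ref{lem-Ideal} with $\Y = \emptyset$.
\end{itemize}
Then partition $V_w$ into sets $A_c$, one for each child $c$ of $w$, by Lemma~\ref{lem-Split}(1) with $\Y = \emptyset$.

Corollary~\ref{cor-Entry} has two consequences. A minimal point of $\X$ is one of the points $p_r$ or has a leaf as its color. Also, if $w$ is not a root, then every entry point of $A_w$ that is not minimal in $\X$ has color $w$.

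Let $z$ have a color $w$ that is not a leaf. The cell $A_w \sm V_w$ has no infinite c.e.\ subset, so every c.e.\ set in which $z$ lies has infinite intersection with $V_w$. By compactness, some point above $z$ lies in $V_w$. Hence, for each child $c$ of $w$, some point above $z$ lies in $A_c$. The entry point of $A_c$ below that point is above $z$ and has color $c$. Iterating this observation shows that $t$ has a section.

Moreover, every $q \geq p_r$ is in the range of a section of the restriction of $t$ to $A_r$. Send $r$ to $p_r$, send $t(q)$ to $q$, send each $w$ with $r < w < t(q)$ to the entry point of $A_w$ below $q$, and treat the remaining nodes by the same observation.

Given $\Gamma$, let $S_1$ consist of the members of $\Gamma$ that are above or equal to a minimal point whose color is a leaf. These are incomparable with the other members of $\Gamma$. Let $S_0 \subseteq \X$ be the union of the range of one section of $t$ and, for each $q \in \Gamma \sm S_1$, the range of a section through $q$ as above. Let $S$ be the disjoint union of $S_0$ and $S_1$, let $\iota$ and $\rho$ be the evident maps, and let $\sigma = t \circ \rho$.

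The forest $S_0$ has exactly one point of each root color, and each of its points is on one of the chosen sections. So a point of $S_0$ of color $w$ has below it in $S_0$ points of all colors $<w$, and has above it in $S_0$ points of all colors $>w$. It follows that $(S,\sigma)$ is an unfolding.
\end{proof}

\begin{Lemma}\label{lem-Realize}
Let $T$ be a finite forest, let $t$ be a $T$-coloring with a section, and let $(S,\sigma)$ be an unfolding of $T$. Then there is an $S$-coloring $u$ with a section such that $\sigma \circ u = t$.
\end{Lemma}

\begin{proof}
Define ideals $I_w$ of $\E$ by recursion from the leaves of $T$. Put $W \in I_w$ if there are sets $W^c \in I_c$, one for each child $c$ of $w$, such that $W \cap t^{-1}(w) \subseteq^* \bigcup_c W^c$. Each $I_w$ has a $\Sigma^0_3$ index set. Let $K_w$ be the set of points lying in no member of $I_w$. This set is closed downward, and
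\[
z \in K_w \quad\Leftrightarrow\quad \text{some $z' \geq z$ has color $w$ and is in $K_c$ for every child $c$ of $w$.} \tag{$*$}
\]
The implication from right to left is immediate, and the converse is by compactness.

By ($*$) and induction from the leaves, a section of $t$ sends each $w$ into $K_w$. Also by ($*$), if $z \in K_w$ and $t(z) \geq w$, then $t(z) = w$, and for each child $c$ of $w$ there is a point of $K_c$ of color $c$ above $z$.

\begin{Claim*}
Let $s \in S_0$, let $w = \sigma(s)$, let $A \subseteq t^{-1}(\up w)$ be c.e., and let $z \in K_w$ lie in $A$. If $s$ is not a root, suppose also that $p < z$ is a point not lying in $A$. Then $A$ has an $(\up s)$-coloring $u$ with $\sigma \circ u = t$ on $A$ and with a section. If $s$ is not a root, the section takes its values above $p$.
\end{Claim*}

\begin{proof}[Proof of Claim]
Use induction from the leaves of $S_0$. Let $s_1,\dots,s_m$ be the children of $s$. We find pairwise disjoint c.e.\ sets $B_i \subseteq A \cap t^{-1}(\up \sigma(s_i))$ and a point $z_0$, above $p$ if $p$ is given, such that
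\begin{itemize}
\item $A \sm \bigcup_i B_i \subseteq t^{-1}(w)$, and $z_0$ lies in $A \sm \bigcup_i B_i$;
\item for each $i$, some point of $K_{\sigma(s_i)}$ above $z_0$ lies in $B_i$.
\end{itemize}
We then color each $B_i$ by the induction hypothesis, with $z_0$ in place of $p$. The rest of $A$ gets color $s$, and the section sends $s$ to $z_0$.

First suppose that no $s_i$ is mapped to $w$. Let $z_0 = z$. For each child $c$ of $w$, apply Lemma~\ref{lem-Split}(1) with $\Y = I_c$ to divide $A \cap t^{-1}(\up c)$ among the $s_i$ that are mapped to $c$.

Now suppose that $\sigma(s_1) = w$. Then $s$ is not a root, so Lemma~\ref{lem-Split}(2) with $\Y = I_w$ gives $V \subseteq A$ and points $p < z_0 < z_1$ with $z_0,z_1 \in K_w$. Add to $V$ all elements of $A$ of color $>w$. The point $z_0$ has color $w$, so it still does not lie in $V$. By Lemma~\ref{lem-Split}(1), partition $V$ into c.e.\ sets $V_1,\dots,V_m$, each containing a point of $K_w$ above $z_0$. Let $B_i = V_i \cap t^{-1}(\up \sigma(s_i))$. Finally, whenever $\sigma(s_i)$ is a child of $w$, add to $B_1$ the sets $V_i \cap t^{-1}(\up c)$ for the other children $c$ of $w$. These sets are as required.
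\end{proof}

Applying the claim to the roots gives an $S_0$-coloring of $\Nb$ with a section. Now take the trees $S'$ of $S_1$ in turn. If $S'$ is mapped to the leaf $w$, then $t^{-1}(w)$ is an infinite c.e.\ set. It therefore has an infinite computable subset in which none of the finitely many section points chosen so far lies. Recolor this subset with a computable copy of the $S'$-coloring from Lemma~\ref{lem-Canon}.
\end{proof}

\subsection*{The decision procedure}

\begin{Theorem}\label{thm-Dec}
The $\Sigma_3$-theory of $\E$ in the counting language is decidable.
\end{Theorem}

\begin{proof}
Consider a sentence $\exists x_1 \cdots \exists x_n \forall y_1 \cdots \forall y_m\, \varphi$ with $\varphi$ existential. Let $P = \{0,1\}^n$ and $P' = \{0,1\}^{n+m}$. A \emph{$P$-profile} is a pair $(T,\nu)$, where $T$ is a non-empty finite $P$-forest and $\nu \colon P \to \Nb \cup \{\infty\}$ takes the value $\infty$ exactly on the labels used in $T$. A $P'$-profile $(S,\nu')$ \emph{extends} $(T,\nu)$ if
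\begin{itemize}
\item $|S| \leq (\beta(P')+1)|T|$;
\item there is a $\sigma$ making $S$ an unfolding of $T$ such that $\lambda_S(s)$ is over $\lambda_T(\sigma(s))$ for all $s$;
\item each $\nu(c)$ is the sum of $\nu'(c')$ for $c'$ over $c$.
\end{itemize}
We show that the sentence is true if and only if there is a $P$-profile $(T,\nu)$ with $|T| \leq \beta(P)$ all of whose extensions are accepted by the algorithm of Lemma~\ref{lem-Exist} for $\varphi$.

Suppose that the $P$-coloring $a$ witnesses the sentence. Take $T$ and $t$ for $a$ from Lemma~\ref{lem-Forest}, and let $(S,\nu')$ extend $(T,\nu_a)$. Take $u$ from Lemma~\ref{lem-Realize}. A finite change to $\lambda_S \circ u$ gives a refinement $f$ of $a$ with $\nu_f = \nu'$. The coloring $u$ and its section show that $S$ is equivalent to $(\X,f)$. Since $f$ satisfies $\varphi$, the algorithm accepts $(S,\nu')$.

Conversely, suppose that all extensions of $(T,\nu)$ are accepted. Take $t$ from Lemma~\ref{lem-Canon}, and change $\lambda_T \circ t$ finitely to obtain a coloring $a$ with $\nu_a = \nu$. Let $f$ be any $P'$-coloring that refines $a$. By Lemma~\ref{lem-Forest}, there is a monotone map preserving $f$-colors from $\X$ into a set $\Gamma \subseteq \X$ with $|\Gamma| \leq \beta(P')$. Take $S$, $\iota$, and $\rho$ for $\Gamma$ from Lemma~\ref{lem-Canon}, and label $S$ by $f \circ \rho$. Then $S$ is equivalent to $(\X,f)$, and $(S,\nu_f)$ extends $(T,\nu)$. Hence $f$ satisfies $\varphi$, and $a$ witnesses the sentence.

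The algorithm inspects only $\min(\nu',k)$. The set of these truncations, for a given $S$, does not change if a finite value $\nu(c) > 2^m k$ is replaced by $2^m k$. So the criterion can be checked by a finite search.
\end{proof}

\section{A \texorpdfstring{$\Sigma_4$}{Sigma-4} sentence expressing that a machine does not halt}\label{sec-Undec}

We use machines whose registers never decrease. The \emph{pattern} of $m \in \Nb^d$ is $\{(k,l) : m_k < m_l\}$. A \emph{machine} $M$ consists of a number $d$ and a function $\delta$ that assigns to each $\pi \subseteq \{1,\dots,d\}^2$ either $\halt$ or a vector in $\{0,1\}^d$. Its run starts at $m(0) = (0,\dots,0)$. If $m(t)$ has pattern $\pi$, then the run stops if $\delta(\pi) = \halt$, and otherwise $m(t+1) = m(t) + \delta(\pi)$.

Halting is undecidable for these machines because they simulate Minsky's counter machines~\cite{Minsky}. Represent each counter, and a $0$--$1$ flag for each instruction, as the difference of its own pair of registers. The pattern shows which differences are zero, and one step can change each difference by $-1$, $0$, or $1$. When all flags are $0$, the machine raises the flag of the first instruction.

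\subsection*{The sentence}

Fix a machine $M$. Our sentence asserts the existence of c.e.\ sets
\[
C, \qquad \vec{X} = \bigl(U, L_0, L_1, L_2, (D^\eps_k)\bigr), \qquad Q, \qquad (V^\eps_k),
\]
where $\eps \in \{0,1\}$ and $1 \leq k \leq d$. A number has \emph{letter} $a$ if it is in $L_a$ and in neither of the other two sets $L_b$. Letters are added modulo $3$.

The idea is that, modulo a filter, the letters divide $Q$ into successive levels. A set represents the value $j$ if it covers exactly the first $j$ levels. The sets $V^0_k$ and $V^1_k$ are two banks of registers, and the sets $D^\eps_k$ are upper bounds on them. Whenever one bank holds a configuration, the other bank must reach the next configuration if its bounds permit. The tuple $\vec{X}$ must imitate every other tuple somewhere. In particular, it must imitate a tuple whose bounds rise one step at a time.

From now on, a \emph{filter} is a filter in the Boolean algebra of computable sets. A set $Y \subseteq \Nb$ is \emph{$F$-null} if it is disjoint from a member of the filter $F$. We write $Y \subseteq_F Y'$ if $Y \sm Y'$ is $F$-null, and we use $=_F$ and ``almost every'' accordingly. A set $B$ is \emph{$F$-small in $A$} if every split of $A$ contained in $B$ is $F$-null.

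A proper filter $F$ is \emph{admissible} if every computable set that is contained in $U$ or disjoint from $U$ is $F$-null. In this case finite sets are $F$-null and $U$ is not. For a c.e.\ set $H$, let $F_H$ be the filter generated by the complements of the computable subsets of $U$ and the complements of the computable sets $R$ with $R \cap U \subseteq H$. If $F_H$ is proper, then it is admissible.

\begin{Definition}\label{def-Ladder}
An \emph{$F$-ladder} is a chain $U \supseteq A_0 \supseteq A_1 \supseteq A_2 \supseteq A_3$ of c.e.\ sets with the following properties.
\begin{enumerate}[label=(L\arabic*)]
\item Each $Q \sm A_i$ is c.e.
\item There is an $a$ such that, for each $i \leq 2$, almost every element of $Q \cap (A_i \sm A_{i+1})$ has letter $a+i$.
\item For each $i \leq 2$, $A_{i+1}$ is $F$-small in $A_i$.
\item Every computable $R \subseteq U$ satisfies $R \subseteq^* A_0 \cup Q$.
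\end{enumerate}
A set $H$ and chains $A^1,\dots,A^d$ \emph{display $\pi$ in bank $\eps$} if $F = F_H$ is proper, each $A^k$ is an $F$-ladder, and the following hold for all $k$ and $l$.
\begin{enumerate}[label=(D\arabic*)]
\item $Q \sm A^k_0 \subseteq_F V^\eps_k$, and $V^\eps_k \cap A^k_0$ is $F$-small in $Q$.
\item If $(k,l) \in \pi$, then $A^l_0 \subseteq A^k_1$. If $(k,l) \notin \pi$, then $A^k_0 \subseteq A^l_0$.
\end{enumerate}
\end{Definition}

\begin{Definition}
The sentence $\Phi_M$ says that there are $C$, $\vec{X}$, $Q$, and $(V^\eps_k)$ satisfying the following conditions.
\begin{enumerate}[label=(S\arabic*)]
\item For every tuple $\vec{X}^*$ of c.e.\ sets of the same length as $\vec{X}$, there is a computable $R$ such that $R \cap C$ is not computable and $\vec{X}$ agrees with $\vec{X}^*$ on $R \cap C$.
\item $Q \subseteq U$, and $V^\eps_k \subseteq D^\eps_k$ for all $\eps$ and $k$.
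\item Whenever $H,A^1,\dots,A^d$ display $\pi$ in bank $\eps$, we have $\delta(\pi) \neq \halt$ and
\[
\bigwedge_k \Bigl(Q \sm A^k_{\delta(\pi)_k} \subseteq_{F_H} D^{1-\eps}_k\Bigr) \;\rightarrow\; \bigwedge_k \Bigl(Q \sm A^k_{\delta(\pi)_k} \subseteq_{F_H} V^{1-\eps}_k\Bigr).
\]
\end{enumerate}
\end{Definition}

Condition (S1) is a version for tuples of Harrington's definition of creativity.

\begin{Lemma}\label{lem-Sigma4}
The sentence $\Phi_M$ can be written, effectively in $M$, as a $\Sigma_4$ sentence in the language of lattices.
\end{Lemma}

\begin{proof}
Inclusions between Boolean combinations of c.e.\ sets are quantifier-free. A c.e.\ set is computable if and only if it is complemented, which is $\Sigma_1$. Thus (S1) is $\Pi_3$.

A Boolean combination $Y$ is $F_H$-null if and only if there are computable $R$ and $R'$ with $R \cap U \subseteq H$, $R' \subseteq U$, and $Y \subseteq R \cup R'$. This is $\Sigma_1$. So (L1) and (L2) are $\Sigma_1$, properness of $F_H$ is $\Pi_1$, and $F_H$-smallness is $\Pi_2$.

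Condition (L4) is equivalent to the $\Pi_2$ statement that every c.e.\ $W \supseteq A_0 \cup Q$ with $W \cup U = \Nb$ is computable. Indeed, for such a $W$, reduction gives a computable $R \subseteq U$ with $W \cup R = \Nb$, so (L4) makes $W$ cofinite. If instead $R$ is a counterexample to (L4), then $(\Nb \sm R) \cup A_0 \cup Q$ is coinfinite, and every coinfinite c.e.\ set has a non-computable c.e.\ superset.

Hence displaying is $\Pi_2$. The implication in (S3) is between $\Sigma_1$ formulas, and there are finitely many $\pi$ and $\eps$. So (S3) is $\Pi_3$.
\end{proof}

\subsection*{Machines that do not halt}

Fix any tuple $\vec{X}$. We construct $Q$ by enumerating elements of $U$ at generic times. This forces any two ladders that start at the same level to agree about the next level.

An \emph{event} is a primitive recursive set of pairs. We write $\tau(x)$ for the stage at which our construction puts $x$ into $Q$, with $\tau(x) = \infty$ if $x \notin Q$. A number $x$ is a \emph{candidate} for an event $E$ if there is an $s \leq \tau(x)$ with $x \in U[s]$ and $(x,s) \in E$.

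\begin{Lemma}\label{lem-Generic}
There is a computable construction of a set $Q \subseteq U$ such that, for every event $E$ with infinitely many candidates, some $x \in Q$ satisfies $(x,\tau(x)) \in E$ and some candidate for $E$ is not in $Q$.
\end{Lemma}

\begin{proof}
List the events effectively as $E_0,E_1,\dots$. At stage $s$, consider $i = 0,\dots,s$ in turn. Call $x$ \emph{available} if $x \in U[s]$, $(x,s) \in E_i$, and $x$ is not yet in $Q$. If $i$ has never enumerated a number and some available number is not protected by any $j < i$, then $i$ enumerates the least such number into $Q$. After this, if $i$ protects no number outside $Q$ and some number is still available, then $i$ protects the least one.

Each $i$ enumerates at most one number. A number protected by $i$ can be enumerated only by some $j \leq i$, so $i$ protects finitely many numbers in total. Consequently, all but finitely many candidates $x$ for $E_i$ are, at some stage $s > x$, available to $i$ and not protected by any $j < i$. If there are infinitely many candidates, then $i$ enumerates one of them and protects another forever.
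\end{proof}

Fix this $Q$ for the rest of the subsection.

\begin{Lemma}\label{lem-Transfer}
Let $F$ be admissible.
\begin{enumerate}[(1)]
\item If the set of candidates for an event $E$ is not $F$-null, then $\{x \in Q : (x,\tau(x)) \in E\}$ is not $F$-null.
\item If a c.e.\ set $A_0 \subseteq U$ satisfies \textup{(L4)}, then $Q \cap A_0$ is not $F$-null.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $R = W_e \in F$. The elements of $R$ that enter $U$ strictly before they enter $W_e$ form a computable subset $R'$ of $U$. So $R \sm R' \in F$.

For (1), infinitely many candidates for $E$ are in $R \sm R'$. They are candidates for the event $\{(x,s) \in E : x \in W_e[s]\}$. By Lemma~\ref{lem-Generic}, some $x \in Q \cap R$ has $(x,\tau(x)) \in E$. This proves (1), as $R$ was arbitrary.

For (2), the set $N = U \cap (R \sm R')$ is infinite. Let $Y$ consist of the elements of $N$ that exceed all elements of $N$ entering $U$ at earlier stages. Then $Y$ is infinite and computable. For each $n$, the relation ``$x > n$, $x \in Y$, and $x$ enters $U$ at stage $s$'' is an event, and its candidates are the elements of $Y$ above $n$. So $Y \sm Q$ is infinite by Lemma~\ref{lem-Generic}. By (L4), $R$ meets $A_0 \sm Q$. Thus $A_0 \sm Q$ is not $F$-null. Its elements are candidates for the event $\{(x,s) : x \in A_0[s]\}$, so (1) applies.
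\end{proof}

Being a ladder is arithmetically too complicated for Lemma~\ref{lem-Ideal}, so we use a weaker notion that refers to enumerations. Given indices for a chain $U \supseteq A_0 \supseteq \dots \supseteq A_3$, let $\alpha_i(x)$ be the least $s$ with $x \in A_i[s] \cap U[s]$, or $\infty$ if there is none. The chain is an \emph{$F$-link} if it satisfies (L1), (L2), and
\[
\text{for each $i \leq 2$, almost every $x \in Q \cap A_{i+1}$ has $\alpha_i(x) < \tau(x)$.} \tag{T}
\]

\begin{Lemma}\label{lem-Link}
Let $F$ be admissible.
\begin{enumerate}[(1)]
\item Every $F$-ladder is an $F$-link.
\item If $A$ is an $F$-link and $Q \cap A_0$ is not $F$-null, then $Q \cap (A_0 \sm A_1)$ is not $F$-null.
\item If $A$ and $B$ are $F$-links and $Q \cap A_0 =_F Q \cap B_0$, then $Q \cap A_1 =_F Q \cap B_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), let $Y = \{x \in Q \cap A_{i+1} : \tau(x) \leq \alpha_i(x)\}$. Given $x \in A_i$, we can decide whether $\tau(x) \leq \alpha_i(x)$. If so, then $x \in Q$, and (L1) lets us decide whether $x \in A_{i+1}$. Thus $Y$ is a split of $A_i$ contained in $A_{i+1}$, and it is null by (L3).

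For (2), we may assume that $Q \cap A_1$ is not null. By (T), almost all of its elements are candidates for the graph of $\alpha_0$. So $\{x \in Q : \tau(x) = \alpha_0(x)\}$ is not null by Lemma~\ref{lem-Transfer}. By (T), almost all of this set is in $A_0 \sm A_1$.

For (3), we may assume that $Q \cap A_0$ is not null. Let $a$ and $b$ be the letters given by (L2) for $A$ and $B$, and let $\beta_i$ be the entry times for $B$.

\begin{Claim*}
If $j \in \{1,2\}$ and $Q \cap (B_{j+1} \sm A_1)$ is not null, then $b + j \in \{a, a+1\}$.
\end{Claim*}

\begin{proof}[Proof of Claim]
By (T) for $B$, almost all elements of this set are candidates for the event $\{(x,s) : s = \beta_j(x) < \alpha_1(x)\}$. Hence $Z = \{x \in Q : \tau(x) = \beta_j(x) < \alpha_1(x)\}$ is not null. By (T) for $B$, almost every $x \in Z$ is in $B_j \sm B_{j+1}$ and so has letter $b+j$. By the hypothesis of (3) and by (T) for $A$, almost every $x \in Z$ is in $A_0 \sm A_2$ and so has letter $a$ or $a+1$.
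\end{proof}

Suppose that $b = a+1$. The set $Q \cap (A_0 \sm A_1)$ is not null by (2). Almost all of its elements are in $B_0$ and have letter $b+2$, and so are in $B_2$. The claim with $j = 1$ gives $a+2 \in \{a,a+1\}$, which is false. By symmetry $a \neq b+1$ as well, so $a = b$.

Almost every element of $Q \cap (B_1 \sm A_1)$ now has letter $b$, and so is in $B_3$. By the claim with $j=2$, this set is null. By symmetry, $Q \cap (A_1 \sm B_1)$ is also null.
\end{proof}

\begin{Proposition}\label{prop-NoHalt}
If $M$ does not halt, then $\E \models \Phi_M$.
\end{Proposition}

\begin{proof}
Let $C = \{\la e,x \ra : x \in \emptyset'\}$. Let $\vec{X}$ agree on the column $\{\la e,x \ra : x \in \Nb\}$ with the $e$th tuple of c.e.\ sets of the appropriate length. Then (S1) holds. Take $Q$ from Lemma~\ref{lem-Generic}. The strategy is to advance each bank to every configuration of the true run that its bounds permit.

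An \emph{$(\eps,t)$-certificate} consists of a computable set $R$ and chains $B^0,\dots,B^{n-1}$, where $n = \max_k m_k(t)$, subject to the following conditions. Write $G_0 = Q$ and $G_{j+1} = Q \cap B^j_1$.
\begin{itemize}
\item Each $B^j$ is a link for the principal filter generated by $R$.
\item $R \cap Q \cap B^j_0 = R \cap G_j$ for each $j < n$.
\item $R \cap (Q \sm G_{m_k(t)}) \subseteq D^\eps_k$ for each $k$.
\end{itemize}
Given indices for the chains, for $R$ and its complement, and for the sets in (L1), these conditions are $\Pi^0_2$. So the sets $R \cap (Q \sm G_{m_k(t)})$, taken over all $t$ and all $(\eps,t)$-certificates, form a $\Sigma^0_3$ family $\Y^\eps_k$. Apply Lemma~\ref{lem-Ideal} to $Q$ and $\Y^\eps_k$, and let $V^\eps_k$ be the intersection of the resulting set with $D^\eps_k$. Then (S2) holds, and $Y \subseteq^* V^\eps_k$ for all $Y \in \Y^\eps_k$.

To verify (S3), suppose that $H,A^1,\dots,A^d$ display $\pi$ in bank $\eps$. Let $p$ be any ultrafilter of computable sets extending $F_H$. Then $p$ is admissible, and each $A^k$ is a $p$-link. Say that a certificate is \emph{in $p$} if its set $R$ is. By Lemma~\ref{lem-Link}(3) and induction on $j$, all certificates in $p$ that define $G_j$ define the same set up to $=_p$. These sets decrease with $j$ up to $=_p$.

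By (D1), there is an $R_0 \in p$ such that, for each $k$, the split $R_0 \cap (Q \sm A^k_0)$ of $Q$ is contained in $V^\eps_k$. By Lemma~\ref{lem-Ideal}(2), it is covered by finitely many members of $\Y^\eps_k$ and a computable subset of $Q$. That computable set is $p$-null, as are the members coming from certificates that are not in $p$. Consider the remaining certificates, for all $k$, together with the trivial $(\eps,0)$-certificate with $R = \Nb$. Choose one with the greatest $t$. Since registers never decrease, $Q \sm A^k_0 \subseteq_p Q \sm G_{m_k(t)}$ for every $k$.

For the chosen certificate, $R \cap (Q \sm G_{m_k(t)}) \cap A^k_0$ is a split of $Q$ that is, up to a finite set, contained in $V^\eps_k \cap A^k_0$. It is null by (D1). Therefore
\[
Q \cap A^k_0 =_p G_{m_k(t)} \quad\text{for every $k$.}
\]
By Lemma~\ref{lem-Transfer}(2) and Lemma~\ref{lem-Link}(2), $G_{m_k(t)} \sm A^k_1$ is not $p$-null. By Lemma~\ref{lem-Link}(3), $Q \cap A^k_1 =_p G_{m_k(t)+1}$ whenever $m_k(t) < n$.

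We can now identify $\pi$. If $(k,l) \in \pi$, then $G_{m_l(t)} \subseteq_p A^k_1$ by (D2), which forces $m_k(t) < m_l(t)$. If $m_k(t) < m_l(t)$, then $G_{m_l(t)} \subseteq_p A^k_1$, so $A^k_0 \nsubseteq A^l_0$, and $(k,l) \in \pi$ by (D2). Thus $\pi$ is the pattern of $m(t)$. In particular, $\delta(\pi) \neq \halt$.

Assume the hypothesis of the implication in (S3). If $\max_k m_k(t+1) = n+1$, append to the certificate a link $A^k$ with $m_k(t) = n$. In either case, $Q \cap A^k_{\delta(\pi)_k} =_p G_{m_k(t+1)}$ for every $k$. All conditions for a $(1-\eps,t+1)$-certificate then hold modulo $p$. There are finitely many conditions, so after shrinking $R$ within $p$ we have such a certificate. Hence $Q \sm A^k_{\delta(\pi)_k} \subseteq_p V^{1-\eps}_k$ for every $k$.

Finally, a set $Y$ that is $p$-null for every ultrafilter $p \supseteq F_H$ is $F_H$-null. Otherwise $F_H$ would be disjoint from the ideal of computable sets that miss $Y$, and it would extend to an ultrafilter disjoint from that ideal. This proves (S3).
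\end{proof}

\subsection*{Machines that halt}

\begin{Proposition}\label{prop-Halt}
If $M$ halts, then $\E \not\models \Phi_M$.
\end{Proposition}

\begin{proof}
Let $m(t^*)$ be the last configuration of $M$, and suppose that $C$, $\vec{X}$, $Q$, and $(V^\eps_k)$ satisfy (S1)--(S3). We build a tuple $\vec{X}^*$ that leads the banks through the run of $M$. We do not know which set $R$ condition (S1) will return, so we prepare a copy of the construction for every possible $R$.

By (S1), $C$ is infinite. Define pairwise disjoint sets $Z_e \subseteq W_e \cap C$ by considering the elements of $C$ one at a time as they appear. When $x$ enters $C$ at stage $s$, find the least $\la e,j \ra \leq s$, if any, such that $x \in W_e[s]$, $Z_e$ has exactly $j$ elements so far, and $x$ exceeds them all. Put $x$ into $Z_e$. Each pair acts at most once. If $W_e$ is computable and $W_e \cap C$ is not, then infinitely many elements of $C$ enter $W_e$ before $C$, as otherwise $W_e \sm C$ would be c.e. In this case $Z_e$ is infinite. Let $h_e$ list $Z_e$ in increasing order. The functions $h_e$ are uniformly partial computable, and each $Z_e$ is computable.

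Identify $\Nb$ with $\Nb \times \Nb^{<\Nb}$ in the domain of $h_e$, and define
\[
P_{e,\sigma} = \{h_e(y,\rho) : \rho \supseteq \sigma\}, \qquad U^* = \{h_e(y,\rho) : e \in \Nb,\ \rho \in \Nb^{<\Nb},\ y \in \emptyset'\}.
\]
The sets $P_{e,\sigma}$ are uniformly c.e., and each is computable.

Let $S_0 = U^*$. For $j \leq t^*+2$, obtain $S_{j+1} \subseteq S_j$ from Lemma~\ref{lem-Ideal} with $\Y = \emptyset$. Every split of $S_j$ contained in $S_{j+1}$ is then computable, being a split of a computable set. Every computable $R \subseteq U^*$ satisfies $R \subseteq^* S_j$ for each $j$. Choose computable enumerations with $S_{j+1}[s] \subseteq S_j[s]$, and let
\[
A^*_0 = \Nb, \qquad A^*_j = \{x : \exists s\, (x \in S_j[s] \sm Q[s])\} \quad\text{for $1 \leq j \leq t^*+3$.}
\]
These sets decrease, and each $Q \sm A^*_j$ is c.e. For $j \geq 1$, $A^*_j$ is a split of $S_j$ and $S_j \subseteq A^*_j \cup Q$.

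Let $L^*_a$ be the union of the c.e.\ sets $Q \cap (A^*_j \sm A^*_{j+1})$ for $j \leq t^*+2$ with $j \equiv a \pmod 3$. Obtain $D^{*\eps}_k$ by applying Lemma~\ref{lem-Ideal} to $Q$ and the family of all sets
\[
P_{e,\rho} \cap \bigl(Q \sm A^*_{m_k(|\rho|)}\bigr), \quad\text{where $e \in \Nb$, $|\rho| \leq t^*$, and $|\rho| \equiv \eps \pmod 2$.} \tag{$\star$}
\]
This defines $\vec{X}^*$. By (S1), there is an $e$ such that $Z = Z_e$ is infinite and $\vec{X}$ agrees with $\vec{X}^*$ on $Z$. Fix this $e$, and write $P_\sigma = P_{e,\sigma}$ and $A_j = U \cap (A^*_j \cup (\Nb \sm Z))$. For every $j$, $A_j \cap Z$ is a split of $S_j$, and $S_j \cap Z \subseteq A_j \cup Q$.

For a string $\sigma$, obtain $H_\sigma$ by applying Lemma~\ref{lem-Ideal} to $U$ and the family consisting of $U \sm P_\sigma$ and the sets $U \cap P_{\sigma n}$ for $n \in \Nb$. Let $F_\sigma = F_{H_\sigma}$. By that lemma, a subset of $U$ is $F_\sigma$-null if and only if it is covered by $\Nb \sm P_\sigma$, finitely many sets $P_{\sigma n}$, and a computable subset of $U$. The set $U \cap \{h_e(y,\sigma) : y \in \Nb\}$ is not computable, so $U$ is not null and $F_\sigma$ is proper. Notice also that an $F_\sigma$-null subset of $U$ is $F_{\sigma n}$-null for all sufficiently large $n$.

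For $j \leq t^*$, the chain $(A_j,A_{j+1},A_{j+2},A_{j+3})$ is an $F_\sigma$-ladder.
\begin{itemize}
\item (L1) holds because $Q \subseteq U$, so that $Q \sm A_i = Z \cap (Q \sm A^*_i)$.
\item (L2) holds because $Z \in F_\sigma$ and each $L_a$ agrees with $L^*_a$ on $Z$.
\item For (L3), let $Y \subseteq A_{i+1}$ be a split of $A_i$. Then $Y \cap Z$ is a split of $S_i$ contained in $S_{i+1}$. So it is a computable subset of $U$, and $Y$ is null.
\item For (L4), let $R \subseteq U$ be computable. Then $R \sm Z \subseteq A_j$ and $R \cap Z \subseteq^* S_j \cap Z \subseteq A_j \cup Q$.
\end{itemize}

\begin{Claim*}
Let $t \leq t^*$, let $\eps$ be the parity of $t$, and let $|\sigma| = t+1$. Suppose that
\[
Q \sm A_{m_k(t)} \subseteq_{F_\sigma} V^\eps_k \quad\text{for every $k$.} \tag{$\dagger_t$}
\]
Then $H_\sigma$ and the ladders starting at $A_{m_1(t)},\dots,A_{m_d(t)}$ display the pattern of $m(t)$ in bank $\eps$.
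\end{Claim*}

\begin{proof}[Proof of Claim]
Only the smallness condition in (D1) needs proof. Let $Y \subseteq V^\eps_k \cap A_{m_k(t)}$ be a split of $Q$. By (S2), $Y \cap Z$ is a split of $Q$ contained in $D^{*\eps}_k$. So it is covered by a computable subset of $Q$ and finitely many sets~($\star$) with our fixed $e$. Those with $|\rho| \leq t$ are disjoint from $A_{m_k(t)}$. By parity, the others have $|\rho| \geq t+2$, so each is disjoint from $P_\sigma$ or contained in some $P_{\sigma n}$. Hence $Y$ is $F_\sigma$-null.
\end{proof}

We show by induction that for each $t \leq t^*$, ($\dagger_t$) holds for some $\sigma$ of length $t+1$. For $t = 0$ this is trivial because $Q \subseteq U = A_0$. Suppose that ($\dagger_t$) holds for $\sigma$, where $t < t^*$. Taking $\rho = \sigma$ in ($\star$) shows that $Q \sm A_{m_k(t+1)} \subseteq_{F_\sigma} D^{1-\eps}_k$ for every $k$. By the claim and (S3), $Q \sm A_{m_k(t+1)} \subseteq_{F_\sigma} V^{1-\eps}_k$ for every $k$. So ($\dagger_{t+1}$) holds for $\sigma n$ when $n$ is large enough.

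By the claim with $t = t^*$, the halting pattern is displayed. This contradicts (S3).
\end{proof}

\begin{Theorem}\label{thm-Undec}
The $\Sigma_4$-theories of the lattices $\E$ and $\E^*$ are undecidable.
\end{Theorem}

\begin{proof}
By Lemma~\ref{lem-Sigma4} and Propositions~\ref{prop-NoHalt} and~\ref{prop-Halt}, $\Phi_M$ is a $\Sigma_4$ sentence that holds in $\E$ if and only if $M$ does not halt.

The same sentence has the same truth value in $\E^*$. Being c.e., computable, or $F_H$-null is invariant under finite changes to all the sets involved, as are $F_H$-smallness and (L4). The formulas of Lemma~\ref{lem-Sigma4} express these same properties when read modulo finite sets. The remaining conditions are the agreement in (S1), the inclusions in (S2), and the inclusions among $U$ and the sets $A^k_i$. If these hold modulo finite sets, then they become exact on removing a finite set from $R$, from $Q$ and the $V^\eps_k$, and from all the $A^k_i$, respectively.
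\end{proof}

\section{The language of inclusion}\label{sec-Incl}

Passing to the language of inclusion costs at most one block of quantifiers, because the lattice operations are universally definable. In $\E$ it costs exactly one, because an innermost block in that language can only count.

\begin{Lemma}\label{lem-Incl}
Every existential formula in the language of inclusion is effectively equivalent in $\E$ to a quantifier-free formula of the counting language.
\end{Lemma}

\begin{proof}
Let $X_1,\dots,X_n$ be c.e., and let $Y_1,\dots,Y_l \subseteq \Nb$ be arbitrary. Choose a finite set $N$ containing a witness for every non-inclusion among these $n+l$ sets, and let
\[
Y_j' = (Y_j \cap N) \cup \bigcup\{X_i : X_i \subseteq Y_j\}.
\]
Each $Y_j'$ is a c.e.\ subset of $Y_j$ that agrees with $Y_j$ on $N$, and $(\vec{X},\vec{Y}')$ satisfies exactly the same inclusions as $(\vec{X},\vec{Y})$. So an existential formula holds of $\vec{X}$ in $\E$ if and only if it holds of $\vec{X}$ in the power set of $\Nb$.

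The inclusions among $(\vec{X},\vec{Y})$ are determined by which cells of this tuple are non-empty. In the power set, each cell of $\vec{X}$ can be divided arbitrarily among the $2^l$ cells over it. So the truth of the formula is computable from the sizes of the cells of $\vec{X}$, truncated at $2^l$.
\end{proof}

Combining the lemma with Theorems~\ref{thm-Dec} and~\ref{thm-Undec} solves the problem from the introduction.

\begin{Theorem}\label{thm-Main}
In the language of lattices, the $\Sigma_k$-theory of $\E$ is decidable if and only if $k \leq 3$. In the language of inclusion, it is decidable if and only if $k \leq 4$.
\end{Theorem}

\begin{proof}
The first statement is given by Theorems~\ref{thm-Dec} and~\ref{thm-Undec}.

Consider a $\Sigma_4$ sentence in the language of inclusion. Applying Lemma~\ref{lem-Incl} to the negation of its innermost universal part yields an equivalent $\Sigma_3$ sentence of the counting language. Theorem~\ref{thm-Dec} decides it.

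Conversely, consider a $\Sigma_4$ sentence in the language of lattices with matrix $\theta$. Replace $\theta$ by $\forall \vec{z}\,(\psi \rightarrow \theta')$, where $\psi$ says that $\vec{z}$ lists the values of the subterms of $\theta$, and $\theta'$ is $\theta$ written with the variables $\vec{z}$. The formula $\psi$ is universal in the language of inclusion, so the result is an equivalent $\Sigma_5$ sentence of that language. By Theorem~\ref{thm-Undec}, the $\Sigma_5$-theory of $(\E,\subseteq)$ is undecidable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Friedberg}
R.~M. Friedberg, \emph{Three theorems on recursive enumeration}, J. Symbolic Logic \textbf{23} (1958), 309--316.

\bibitem{HarringtonNies}
L.~Harrington and A.~Nies, \emph{Coding in the partial order of enumerable sets}, Adv. Math. \textbf{133} (1998), 133--162.

\bibitem{Herrmann}
E.~Herrmann, \emph{The undecidability of the elementary theory of the lattice of recursively enumerable sets}, Frege Conference 1984 (Schwerin), Akademie-Verlag, Berlin, 1984, 66--72.

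\bibitem{Hirschfeld}
J.~Hirschfeld, \emph{Models of arithmetic and recursive functions}, Israel J. Math. \textbf{20} (1975), 111--126.

\bibitem{Kummer}
M.~Kummer, \emph{The complexity of recursion theoretic games}, Trans. Amer. Math. Soc. \textbf{358} (2006), 59--86.

\bibitem{Lachlan}
A.~H. Lachlan, \emph{The elementary theory of recursively enumerable sets}, Duke Math. J. \textbf{35} (1968), 123--146.

\bibitem{LemppNies}
S.~Lempp and A.~Nies, \emph{Differences of computably enumerable sets}, Math. Log. Q. \textbf{46} (2000), no.~4.

\bibitem{LermanSoare}
M.~Lerman and R.~I. Soare, \emph{A decidable fragment of the elementary theory of the lattice of recursively enumerable sets}, Trans. Amer. Math. Soc. \textbf{257} (1980), 1--37.

\bibitem{Minsky}
M.~L. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem{Nies}
A.~Nies, \emph{Coding methods in computability theory and complexity theory}, Habilitationsschrift, 1998, arXiv:1308.6399.

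\bibitem{Owings}
J.~C. Owings, Jr., \emph{Recursion, metarecursion, and inclusion}, J. Symbolic Logic \textbf{32} (1967), 173--179.

\bibitem{Post}
E.~L. Post, \emph{Recursively enumerable sets of positive integers and their decision problems}, Bull. Amer. Math. Soc. \textbf{50} (1944), 284--316.

\bibitem{Shavrukov}
V.~Yu. Shavrukov, \emph{Duality, non-standard elements, and dynamic properties of r.e.\ sets}, Ann. Pure Appl. Logic \textbf{167} (2016), 939--981.

\bibitem{Soare}
R.~I. Soare, \emph{Recursively Enumerable Sets and Degrees}, Springer-Verlag, Berlin, 1987.

\end{thebibliography}

\end{document}
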